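\documentclass[12pt]{article}

\usepackage{amssymb,amsthm,amsmath}

\def\eps{\varepsilon}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\NN{\mathcal N}
\def\FF{\mathcal F}
\def\la{\langle}
\def\ra{\rangle}
\def\lam{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\pr}{\noindent {\bf Proof: \, }}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{fact}[lemma]{Fact}
\newtheorem*{problem}{Problem}

\title{On packing and covering by translates of random convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a negative answer to the classical question whether the densest
packing by translates of a convex body can always be matched by a lattice
packing. The two densities can be exponentially far apart. For all large $n$
and all integers $1\le N\le 2^{n/4}$ we construct a symmetric convex body
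$K\subset\R^n$ whose translative and lattice packing densities satisfy
$$
   \delta_T(K)\ge \frac{1}{64N}, \qquad \delta_L(K)\le \frac{9n^9}{N^2}.
$$
The resulting ratio $2^{n/4-o(n)}$ is best possible up to the constant in the
exponent. The corresponding question for coverings also has a negative answer:
there are symmetric convex bodies with translative covering density $1+o(1)$
and lattice covering density at least $2-o(1)$.

\bigskip

\noindent {\bf 2020 Subject Classification}: Primary: 52C17, 52A23;
\newline Secondary: 11H31, 52A22.
\end{abstract}

\section{Introduction}
\label{intro}

The simplest way to arrange translates of a convex body $K\subset\R^n$ is to
place them at the points of a lattice. Such an arrangement is described by
$n^2$ numbers, whereas a general arrangement may have no finite description.
It is therefore natural to ask what is lost by using lattices only. Denote by
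$\delta_T(K)$ the supremum of the densities of packings by translates of $K$,
and by $\theta_T(K)$ the infimum of the densities of coverings by translates
of $K$. Let $\delta_L(K)$ and $\theta_L(K)$ be the same quantities for lattice
arrangements. Thus
$$
   \delta_L(K)\le\delta_T(K)\le 1\le\theta_T(K)\le\theta_L(K).
$$
The following problem goes back at least to the monograph of Rogers \cite{R2};
see also \cite[Chapter 1]{BMP}.

\begin{problem}
Is it true that $\delta_T(K)=\delta_L(K)$ for every $n$ and every convex body
$K\subset\R^n$? Is it true that $\theta_T(K)=\theta_L(K)$?
\end{problem}

In the plane the first equality holds for all convex bodies (Rogers \cite{R1}),
and the second for all symmetric ones (L.~Fejes T\'oth \cite{FT}). In every
dimension both hold for convex bodies that tile by translations, since by the
theorem of Venkov \cite{V} and McMullen \cite{M} such bodies admit lattice
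tilings. Lattices can be beaten if one gives up convexity \cite{St} or allows
rotated copies \cite{BK}. For translates of a convex body the equalities have
long been expected to fail in high dimensions. For instance, the best known
packing of balls in $\R^{10}$ is denser than every known lattice packing
\cite{CS}. The difficulty is that a proof has to rule out {\em all} lattices.
Known general estimates, such as Blichfeldt's bound for packings of balls
\cite{Bl2} or the recent bound $\theta_T(K)\ge cn\ln n$ for suitable $K$
\cite{O}, apply to lattice and non-lattice arrangements alike. We are not aware
of an earlier example, in any dimension, for which either equality has been
proved to fail.

Our main result shows that the first equality fails by an exponential factor.

\begin{theorem}\label{mainth}
There is an absolute constant $n_0$ such that for every $n\ge n_0$ and every
integer $1\le N\le 2^{n/4}$ there exists a symmetric convex body
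$K\subset\R^n$ with
$$
   \delta_T(K)\ge \frac{1}{64N} \qquad\mbox{and}\qquad
   \delta_L(K)\le \frac{9n^9}{N^2}.
$$
In particular, for some $K$ one has
$\delta_T(K)\ge c\,n^{-9}\,2^{n/4}\,\delta_L(K)$, where $c>0$ is an absolute
constant.
\end{theorem}

The ratio cannot grow faster than exponentially. Indeed, it does not change when
$K$ is replaced by $K-K$, and for symmetric bodies the Minkowski--Hlawka theorem
gives $\delta_L(K)\ge 2^{-n}$ (see \cite{R2}). Hence
$$
   2^{n/4-o(n)}\le \sup_{K\subset\R^n}\frac{\delta_T(K)}{\delta_L(K)}\le 2^n .
$$

The second equality fails as well, even for bodies that almost tile.

\begin{theorem}\label{covth}
There are absolute constants $n_0$ and $c>0$ such that for every $n\ge n_0$
there exists a symmetric convex body $K\subset\R^n$ with
$$
   \theta_T(K)\le 1+e^{-cn} \qquad\mbox{and}\qquad \theta_L(K)\ge 2-\frac 9n .
$$
\end{theorem}

Thus the Venkov--McMullen theorem has no stable version for coverings with
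constants independent of the dimension.

The method is borrowed from a different subject. Litvak, Rudelson and
Tomczak-Jaegermann \cite{LRT}, building on the work of Gluskin \cite{G},
constructed a convex body that is far from all projections of polytopes with few
facets. They treat the number of random vertices of the body as a free
parameter. They put the competing bodies in a well-conditioned position,
discretize them, and take the parameter so large that the probability estimate
for one competitor survives the union bound over the net. We follow this scheme
with lattices as the competitors.

What has to be added is a way to keep one good non-lattice arrangement while
the randomness defeats all lattices. For packings we choose the arrangement
first, as a union of $N$ random cosets of a fixed lattice, and obtain $K$ by
cutting its difference vectors off a Euclidean ball. The cuts remove little
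volume. A dense lattice, however, has many points in the ball, and all of them
would have to be cut off. The cuts are not independent, and we estimate the
probability of this event by combining Blichfeldt's argument with a
step-by-step exposure of the cosets. For coverings we remove small random caps
from a body close to a tile, and repair the holes with a sparse family of
additional translates.

Our results say nothing about the Euclidean ball itself. The constant $n_0$
given by the proofs is large, and we do not know the first dimension in which
the equalities fail. We also do not know whether $\theta_L(K)/\theta_T(K)$ is
unbounded.

Section~\ref{notat} contains the notation, the construction of the random body
for the packing problem, and the statement of the estimate for a single lattice,
Theorem~\ref{single}. In Section~\ref{main} we discretize the set of lattices
and deduce Theorem~\ref{mainth}. Theorem~\ref{single} is proved in
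Section~\ref{expo}, and Theorem~\ref{covth} in Section~\ref{cover}.

\section{Notation and Preliminaries}
\label{notat}

Throughout, $n$ is larger than a suitable absolute constant. We write $|\cdot|$
and $\la\cdot,\cdot\ra$ for the Euclidean norm and inner product, $B$ for the
closed Euclidean unit ball of $\R^n$, and $\kappa$ for its volume. Since $B$
contains a cube of side $2/\sqrt n$, we have $\kappa\ge(2/\sqrt n)^n$. The
Euclidean operator norm is denoted by $\|\cdot\|$. A set $S$ is symmetric if
$S=-S$, and $\|\cdot\|_K$ is the norm whose unit ball is the symmetric convex
body $K$.

All lattices have full rank. The successive minima $\lam_1\le\dots\le\lam_n$ of
a lattice $L$ with respect to $B$ satisfy
\begin{equation}\label{mink}
   \det L\le \lam_1\cdots\lam_n\le \frac{2^n}{\kappa}\det L ,
\end{equation}
and $L$ has a basis $b_1,\dots,b_n$ with $|b_i|\le n\lam_i$; see
\cite[Chapters V and VIII]{C}. If $t$ is uniformly distributed on $\R^n/L$ and
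$W$ is measurable, then
\begin{equation}\label{aver}
   \E\,\#\big((L+t)\cap W\big)=\vol(W)/\det L .
\end{equation}

Let $K$ be a symmetric convex body. A set $P\subset\R^n$ is {\em admissible}
for $K$ if no difference of two distinct points of $P$ lies in the interior of
$K$. This means exactly that the bodies $\frac12K+p$, $p\in P$, form a packing.
If $P$ is a union of $k$ distinct cosets of a lattice $L$, the density of this
packing is
\begin{equation}\label{dens}
   \frac{k\,\vol(K)}{2^n\det L}.
\end{equation}
All four densities of a body are invariant under dilations.

We will use two results on the existence of lattices. The first is Siegel's mean
value theorem \cite{Si}.

\begin{fact}\label{siegel}
For every $\Delta>0$ there is a random lattice $\Lambda\subset\R^n$ of
determinant $\Delta$ such that for every continuous compactly supported
function $f$
$$
   \E\sum_{v\in\Lambda\setminus\{0\}}f(v)=\frac1\Delta\int_{\R^n}f .
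$$
\end{fact}

The second is needed only for coverings. It says that some lattices are good
for packing and covering by balls simultaneously. In this form it is proved by
Erez, Litsyn and Zamir \cite{ELZ}; see also the earlier work of Butler \cite{Bu}.

\begin{fact}\label{round}
For every $\alpha>0$ and every $n\ge n(\alpha)$ there is a lattice in $\R^n$ of
determinant $\kappa$ whose Voronoi cell $V$ satisfies
$\frac13B\subset V\subset(1+\alpha)B$.
\end{fact}

For a countable symmetric set $S\subset\R^n\setminus\{0\}$ put
$$
   Q(S)=\{x\in\R^n \mid \la x,v\ra\le|v|^2 \mbox{ for all } v\in S\}.
$$
This is a closed symmetric convex set, and no point of $S$ lies in its interior.
We say that $v$ {\em cuts off} $x$ if $\la x,v\ra>|v|^2$. To measure the effect
of the cuts we use the function and the weight
$$
   g(v)=\frac{\vol(B\cap(B+v))}{\kappa},\qquad w(S)=\sum_{v\in S}g(v).
$$
The weight is defined in this way for every countable set. The function $g$ is
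even and continuous, it vanishes outside $2B$, and $\int g=\kappa$. For
$|v|\le2$ the set $B\cap(B+v)$ lies between the balls of radii $1-|v|/2$ and
$\sqrt{1-|v|^2/4}$ centered at $v/2$. Therefore
\begin{equation}\label{gbound}
   1-n|v|/2\le g(v)\le(1-|v|^2/4)^{n/2}\qquad (|v|\le2).
\end{equation}

The second part of the next lemma is Blichfeldt's classical argument
\cite{Bl1,Bl2}, carried out in the presence of cuts.

\begin{lemma}\label{blich}
Let $S\subset\R^n\setminus\{0\}$ be a countable symmetric set with
$w(S)\le1/2$, and let $\sqrt{2+2/n}\le R\le2$. Then
$\vol(RB\cap Q(S))\ge R^n\kappa/2$. Moreover, every lattice $L$ with
$\det L<\kappa/(2n)$ has a non-zero point in $RB\cap Q(S)$.
\end{lemma}

\pr
Let $W=B\cap\frac12Q(S)$. If $y\in B\setminus W$, then $\la y,v\ra>|v|^2/2$ for
some $v\in S$. Hence $|y-v|<|y|\le1$, that is, $y\in B+v$. Consequently
$\vol(W)\ge\kappa(1-w(S))\ge\kappa/2$. Since $R\le2$, we have
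$RW\subset RB\cap Q(S)$, which gives the first assertion.

As $\vol(W)>n\det L$, by (\ref{aver}) some coset of $L$ has distinct points
$y_0,\dots,y_n$ in $W$. They satisfy
$$
   \sum_{i<j}|y_i-y_j|^2=(n+1)\sum_i|y_i|^2-\Big|\sum_iy_i\Big|^2\le(n+1)^2 .
$$
Thus $|y_i-y_j|^2\le2+2/n$ for some $i<j$. The non-zero vector $y_i-y_j$ belongs
to $L$, to $RB$, and to $W-W\subset Q(S)$.
\qed

\medskip

From now on let
$$
   \eps=\frac1{24\,n^8}.
$$

\begin{lemma}\label{base}
There is a lattice $\Lambda$ with $\det\Lambda=\kappa/\eps$ such that
$w(\Lambda\setminus\{0\})\le4\eps$ and, for $t$ uniformly distributed on
$\R^n/\Lambda$,
$$
   \P\big(w(\Lambda+t)>2\eps\big)\le \tfrac14\,2^{-n/4}.
$$
\end{lemma}

\pr
Let $\Lambda$ be the random lattice of Fact~\ref{siegel} with
$\Delta=\kappa/\eps$. Then $\E\,w(\Lambda\setminus\{0\})=\eps$. For fixed
$\Lambda$, unfolding the integral over $\R^n/\Lambda$ gives
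$$
   \E_t\,w(\Lambda+t)=\eps,\qquad
   \E_t\,w(\Lambda+t)^2=\frac1\Delta\sum_{v\in\Lambda}(g*g)(v).
$$
By Fact~\ref{siegel}, the terms with $v\ne0$ contribute on average
$\kappa^2/\Delta^2=\eps^2$. So the variance of $w(\Lambda+t)$ in $t$, averaged
over $\Lambda$, equals $\Delta^{-1}\int g^2$. The maximum of $r(1-r^2/4)$ on
$[0,2]$ is $4/(3\sqrt3)<0.77$. Hence, by (\ref{gbound}),
$$
   \frac1\Delta\int g^2\le\eps\,n\int_0^2r^{n-1}(1-r^2/4)^n\,dr
   \le2\eps\,n\,(0.77)^{n-1}.
$$
Applying Markov's inequality twice, we find $\Lambda$ for which
$w(\Lambda\setminus\{0\})\le4\eps$ and the variance is at most
$8\eps n(0.77)^{n-1}$. By Chebyshev's inequality the probability in question
is at most $192\,n^9(0.77)^{n-1}$. This suffices for large $n$, because
$0.77<2^{-1/4}$.
\qed

\medskip

We now define the random body. Fix a lattice $\Lambda$ as in Lemma~\ref{base}.
Call $t\in\R^n/\Lambda$ {\em light} if $w(\Lambda+t)\le2\eps$. Then $t$ and $-t$
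are light simultaneously, and $0$ is not light, as $g(0)=1$. Let $N$ be an
integer with $3n^4<N\le2^{n/4}$, and define $R$ by
\begin{equation}\label{radius}
   (R/2)^n=3n^8/N^2 .
\end{equation}
Then $R\le2$ and $R^n\ge3n^82^{n/2}\ge(2+2/n)^{n/2}$, so $R$ is in the range
of Lemma~\ref{blich}.

Let $t_1,\dots,t_N$ be independent and uniformly distributed on $\R^n/\Lambda$.
For $I\subset\{1,\dots,N\}$ let $D_I$ be the union of $\Lambda\setminus\{0\}$
and of all the cosets $\Lambda+t_i-t_j$ with $i,j\in I$ and $t_i-t_j$ light.
This set is symmetric and does not contain $0$. Put $D=D_{\{1,\dots,N\}}$ and
\begin{equation}\label{body}
   K_N=RB\cap Q(D).
\end{equation}
Every $v\in D$ satisfies $g(v)\le4\eps\le1/2$, and so $|v|\ge1/n$ by
(\ref{gbound}). Thus for every outcome
\begin{equation}\label{incl}
   \tfrac1nB\subset K_N\subset2B .
\end{equation}

The vectors that cut off a given point $x$ fill the open ball of radius $|x|/2$
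centered at $x/2$. Therefore, by (\ref{aver}), for $x\in RB$ and $t$ uniformly
distributed on $\R^n/\Lambda$,
\begin{equation}\label{cut}
   \P\big(\mbox{some } v\in\Lambda+t \mbox{ cuts off } x\big)
   \le\eps\,(R/2)^n=\frac1{8N^2}.
\end{equation}

The following theorem says that a fixed dense lattice is very unlikely to avoid
$K_N$. We postpone its proof to Section~\ref{expo}.

\begin{theorem}\label{single}
For every lattice $L$ with $\det L<\kappa/(2n)$,
$$
   \P\big(L\cap K_N=\{0\}\big)\le 8^{-n^4}.
$$
\end{theorem}

\section{Proof of the main result}
\label{main}

The lattices that we have to rule out, for packings and for coverings
respectively, belong to the families
\begin{align*}
   \FF_p&=\{L \mid \lam_1(L)\ge1/n,\ \ \det L\le\kappa/(3n)\},\\
   \FF_c&=\{L \mid L+2B=\R^n,\ \ \det L\ge(1/2+2/n)\kappa\}.
\end{align*}
We treat the two families together. The first lemma provides sufficiently
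well-conditioned bases.

\begin{lemma}\label{basis}
Every $L\in\FF_p\cup\FF_c$ can be written as $L=T\mathbb Z^n$, where the entries
of the matrix $T$ are at most $n^{3n}$ in absolute value and
$\|T^{-1}\|\le n^{4n}$.
\end{lemma}

\pr
We first check that $n^{-2n}\le\lam_1\le\lam_n\le n^{2n}$. For $L\in\FF_p$ we
have $\lam_1\ge1/n$, and (\ref{mink}) gives $\lam_n\le2^nn^{n-1}$. For
$L\in\FF_c$ the Voronoi cell lies in $2B$. The lattice vectors defining its
facets span $\R^n$ and have length at most $4$. Hence $\lam_n\le4$, and
(\ref{mink}) gives $\lam_1\ge4^{1-n}\kappa/2\ge(2\sqrt n)^{-n}$.

Let the columns of $T$ be a basis $b_1,\dots,b_n$ of $L$ with $|b_i|\le n\lam_i$.
The bound on the entries follows. By Cramer's rule, Hadamard's inequality and
(\ref{mink}), the entries of the $i$-th row of $T^{-1}$ are at most
$$
   \frac{\prod_{j\ne i}|b_j|}{\det L}\le\frac{n^{n-1}\,2^n}{\kappa\,\lam_i}
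   \le n^{n-1}\,n^{n/2}\,n^{2n}
$$
in absolute value. So $\|T^{-1}\|\le n^{4n}$.
\qed

\medskip

Put $\tau=1+3n^{-3}$.

\begin{lemma}\label{net}
Let $\FF$ be one of the families $\FF_p$, $\FF_c$. There is a subfamily
$\NN\subset\FF$ of cardinality at most $\exp(9n^3\ln n)$ with the following
property. For every $L\in\FF$ there is $L_0\in\NN$ such that, for every
symmetric convex body $K$ with $\frac1nB\subset K\subset2B$,
\begin{itemize}
\item[(i)] if $L$ is admissible for $K$, then $\tau L_0\cap K=\{0\}$;
\item[(ii)] if $L+K=\R^n$, then $\tau^{-1}L_0+K=\R^n$.
\end{itemize}
\end{lemma}

\pr
For every $L\in\FF$ fix a matrix $T$ as in Lemma~\ref{basis}. Divide
$[-n^{3n},n^{3n}]$ into $2n^{8n}$ intervals of length $n^{-5n}$. Put two lattices
in the same class if the corresponding entries of their matrices lie in the same
intervals. There are at most $(2n^{8n})^{n^2}\le\exp(9n^3\ln n)$ classes. Let
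$\NN$ contain one lattice from each non-empty class.

Let $L=T\mathbb Z^n$ and $L_0=T_0\mathbb Z^n$ be in the same class, and let
$A=T_0T^{-1}$, so that $L_0=AL$. Since $\|T-T_0\|\le n^{1-5n}$, both $A$ and
$A^{-1}$ differ from the identity by at most $n^{1-n}\le n^{-4}$ in norm.
Therefore, for $x\in K$,
$$
   \|A^{\pm1}x\|_K\le1+n\,|A^{\pm1}x-x|\le1+2n^{-3}<\tau .
$$
If $x\in\tau L_0\cap K$, then $\tau^{-1}A^{-1}x$ is a point of $L$ in the
interior of $K$. This proves (i). If $L+K=\R^n$, then
$\R^n=L_0+AK\subset L_0+\tau K$, which proves (ii).
\qed

\medskip

\noindent
{\bf Proof of Theorem~\ref{mainth}: \ }
If $N\le3n^4$, then $9n^9/N^2\ge1$ and the cube has the required properties.
So assume that $N>3n^4$, and let $K=K_N$ be the random body (\ref{body}). We
consider three events.

\smallskip

(a) {\em $\vol(K)\ge R^n\kappa/4$.} By Lemma~\ref{blich}, the non-random body
$K_0=RB\cap Q(\Lambda\setminus\{0\})$ has volume at least $R^n\kappa/2$. For
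$i\ne j$ the difference $t_i-t_j$ is uniformly distributed. Summing (\ref{cut})
over the ordered pairs, we see that each $x\in K_0$ lies outside $K$ with
probability at most $1/8$. By Fubini's theorem and Markov's inequality,
$\vol(K_0\setminus K)\le\vol(K_0)/2$ with probability at least $3/4$, and then
(a) holds.

\smallskip

(b) {\em There is $J\subset\{1,\dots,N\}$ of cardinality at least $N/2$ such
that $t_i-t_j$ is light for all distinct $i,j\in J$.} By Lemma~\ref{base}, the
expected number of pairs $i<j$ whose difference is not light is at most
$N^22^{-n/4}/8\le N/8$. With probability at least $3/4$ there are at most $N/2$
such pairs. Deleting one index from each of them gives $J$.

\smallskip

(c) {\em $\tau L_0\cap K\ne\{0\}$ for every $L_0\in\NN$,} where
$\NN\subset\FF_p$ is given by Lemma~\ref{net}. Since $\tau^n<3/2$, we have
$\det(\tau L_0)<\kappa/(2n)$. By Theorem~\ref{single} and the union bound, (c)
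fails with probability at most $\exp(9n^3\ln n)\,8^{-n^4}\le1/4$.

\smallskip

Fix an outcome for which (a), (b) and (c) hold. The cosets $\Lambda+t_i$,
$i\in J$, are distinct, because $0$ is not light. Every non-zero difference of
points in their union belongs to $D$, so this union is admissible for $K$. By
(\ref{dens}) and (\ref{radius}),
$$
   \delta_T(K)\ge\frac N2\cdot\frac{R^n\kappa/4}{2^n\,\kappa/\eps}
   =\frac N8\,\eps\,(R/2)^n=\frac1{64N}.
$$

Now let $L$ be any lattice admissible for $K$. By (\ref{incl}),
$\lam_1(L)\ge1/n$. If $\det L\le\kappa/(3n)$, then $L\in\FF_p$, and
Lemma~\ref{net}(i) contradicts (c). Hence $\det L>\kappa/(3n)$. As
$K\subset RB$, we conclude that
$$
   \delta_L(K)\le\frac{R^n\kappa}{2^n\,\kappa/(3n)}=3n\,(R/2)^n=\frac{9n^9}{N^2}.
$$
For the last assertion of the theorem take $N=\lfloor2^{n/4}\rfloor$.
\qed

\medskip

\noindent
{\bf Remarks. 1.} For the body $K_N$ chosen above, the estimate of $\delta_L$ is
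exact up to the polynomial factor. The lattice $\Lambda$ itself is admissible,
and it gives a packing of density at least $1/(32N^2)$.

\noindent
{\bf 2.} If a union of $k$ cosets of a lattice is admissible, then so is the
lattice. Hence such a packing has density at most $k\,\delta_L(K)$. For the body
corresponding to $N=\lfloor2^{n/4}\rfloor$, a periodic packing of density at
least $\delta_T(K)/2$ must therefore have at least $c\,n^{-9}2^{n/4}$ translates
in each period.

\noindent
{\bf 3.} If $K\subset K'\subset sK$, then each of the four densities of $K'$
differs from that of $K$ by a factor of at most $s^n$. So, after an arbitrarily
small change in the bounds, the bodies in Theorems~\ref{mainth} and~\ref{covth}
may be taken to be polytopes, or to be smooth and strictly convex.

\section{Proof of Theorem~\ref{single}}
\label{expo}

One cannot simply multiply the estimates (\ref{cut}) over the points of
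$L\cap RB$. A single coset may cut off many of these points, and the differences
$t_i-t_j$ are dependent. Instead we choose the points one at a time, so that
each of them survives all the cuts revealed so far.

Put $m=n^4$, so that $\eps=1/(24m^2)$. Fix $L$ with $\det L<\kappa/(2n)$.

\begin{lemma}\label{witness}
For every $I\subset\{1,\dots,N\}$ of cardinality at most $2m$ there is a
measurable function $x_I$ of $(t_i)_{i\in I}$ such that for every outcome
$$
   x_I\in L\cap RB\cap Q(D_I),\qquad x_I\ne0 .
$$
\end{lemma}

\pr
The set $D_I$ is the union of $\Lambda\setminus\{0\}$ and at most $4m^2$ cosets
of weight at most $2\eps$. Hence
$$
   w(D_I)\le4\eps+8m^2\eps\le12m^2\eps=1/2 .
$$
By Lemma~\ref{blich}, $L$ has a non-zero point in $RB\cap Q(D_I)$. Let $x_I$ be
the first such point in a fixed enumeration of the finite set $L\cap RB$.
\qed

\medskip

\noindent
{\bf Proof of Theorem~\ref{single}: \ }
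For a sequence $\pi=((i_1,j_1),\dots,(i_m,j_m))$ of ordered pairs of distinct
indices put $I_0=\emptyset$ and $I_s=I_{s-1}\cup\{i_s,j_s\}$. Call $\pi$
{\em proper} if $\{i_s,j_s\}\not\subset I_{s-1}$ for every $s\le m$. For a
proper $\pi$ consider the events
$$
   E_s(\pi)=\big\{\mbox{some } v\in\Lambda+t_{i_s}-t_{j_s}
   \mbox{ cuts off } x_{I_{s-1}}\big\},\qquad s=1,\dots,m.
$$
We claim that
\begin{equation}\label{union}
   \big\{L\cap K_N=\{0\}\big\}\subset
   \bigcup_{\pi\ {\rm proper}}\ \bigcap_{s=1}^mE_s(\pi).
\end{equation}
Indeed, assume that $L\cap K_N=\{0\}$ and that the first $s-1$ pairs have been
chosen. The point $x=x_{I_{s-1}}$ lies in $RB$ but not in $K_N$, so it is cut
off by some $v\in D$. Since $x\in Q(D_{I_{s-1}})$, we have
$v\notin D_{I_{s-1}}$. Thus $v\in\Lambda+t_i-t_j$ for a light difference
$t_i-t_j$ with $\{i,j\}\not\subset I_{s-1}$. We take $(i_s,j_s)=(i,j)$. After
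$m$ steps we obtain (\ref{union}).

Now fix a proper $\pi$. The events $E_1(\pi),\dots,E_{s-1}(\pi)$ and the point
$x_{I_{s-1}}$ are determined by $(t_i)_{i\in I_{s-1}}$. At least one of the
indices $i_s,j_s$ lies outside $I_{s-1}$. Hence, conditionally on these
variables, $t_{i_s}-t_{j_s}$ is uniformly distributed on $\R^n/\Lambda$. By
(\ref{cut}), the conditional probability of $E_s(\pi)$ is at most $1/(8N^2)$.
Therefore
$$
   \P\Big(\bigcap_{s=1}^mE_s(\pi)\Big)\le(8N^2)^{-m}.
$$
There are at most $N^{2m}$ sequences $\pi$, so (\ref{union}) yields
$\P(L\cap K_N=\{0\})\le8^{-m}$.
\qed

\section{Proof of Theorem~\ref{covth}}
\label{cover}

We start from an almost round Voronoi cell. We enlarge it, at a negligible cost
in volume, so that it contains many lattice translates of a small ball. Then we
remove small random caps. The caps destroy every lattice covering of density
noticeably below $2$, while one additional translate of the body fills many
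holes at once.

In this section
$$
   \alpha=10^{-8},\qquad \rho=2\sqrt\alpha,\qquad
   M=\lceil(1+3\alpha)^n/2\rceil,\qquad m=\lceil n^5(1+\alpha)^n\rceil .
$$
Let $\Gamma$ be a lattice given by Fact~\ref{round} and let $V$ be its Voronoi
cell, so that $\vol(V)=\kappa$. Denote by $\sigma$ the uniform probability
measure on $S^{n-1}$. The standard estimate
$\sigma\{u \mid u_1>t\}\le e^{-nt^2/2}$ for $t>0$ gives
\begin{equation}\label{cap}
   \sigma\{u \mid |\la s,u\ra|>1/4\}\le2e^{-n/128}\qquad (|s|\le2).
\end{equation}

\begin{lemma}\label{spikes}
There is a set $\Sigma\subset(1+3\alpha)B$ of $M$ points, all in one coset of
$\Gamma$, such that the symmetric convex body
$$
   H=\conv\big(V\cup(\Sigma+\rho B)\cup(-\Sigma+\rho B)\big)
$$
satisfies $\vol(H\setminus V)\le e^{-n/200}\kappa$.
\end{lemma}

\pr
For almost every $u\in S^{n-1}$ the ray in the direction $u$ meets exactly one
facet of $V$. Let $\nu(u)$ be its outer unit normal, and put
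$$
   \varphi(s)=\sigma\{u \mid |\la s,\nu(u)\ra|>1/4\}.
$$
By Fubini's theorem, rotation invariance and (\ref{cap}), the average of
$\varphi$ over $(1+3\alpha)B$ is at most $2e^{-n/128}$. So
$\varphi\le4e^{-n/128}$ on at least half of the volume of this ball. By
(\ref{aver}), some coset of $\Gamma$ has at least $M$ points in that part of the
ball. Let $\Sigma$ consist of $M$ of them.

For all $u$ outside a set of measure at most $4Me^{-n/128}$ we have
$|\la s,\nu(u)\ra|\le1/4$ for every $s\in\Sigma$. The hyperplane of the
corresponding facet is at distance at least $1/3>1/4+\rho$ from the origin, so
it supports $H$ as well. For such $u$ the ray meets $H$ and $V$ in the same
segment. Since $H\subset(1+3\alpha+\rho)B$, we get
$$
   \vol(H\setminus V)\le4Me^{-n/128}(1+3\alpha+\rho)^n\kappa\le e^{-n/200}\kappa
$$
for large $n$.
\qed

\medskip

Fix such $\Sigma$ and $H$. Let $u_1,\dots,u_m$ be independent with distribution
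$\sigma$, and put
$$
   K=\{x\in H \mid |\la x,u_i\ra|\le1-\alpha \mbox{ for all } i\le m\}.
$$
Then $\frac13B\subset K\subset2B$. If $x\in V$ and $\la x,u\ra>1-\alpha$ for a
unit vector $u$, then
$|x-(1-\alpha)u|^2\le(1+\alpha)^2-(1-\alpha)^2=\rho^2$. Hence
\begin{equation}\label{holes}
   V\setminus K\subset Z+\rho B,\qquad\mbox{where }
   Z=\{\pm(1-\alpha)u_i \mid i\le m\}.
\end{equation}
As $2m\rho^n\le e^{-n/200}$, for every outcome
\begin{equation}\label{volK}
   (1-e^{-n/200})\kappa\le\vol(K)\le(1+e^{-n/200})\kappa .
\end{equation}

The next lemma takes the place of Theorem~\ref{single}.

\begin{lemma}\label{singlecov}
For every lattice $L$ with $\det L\ge(1/2+1/n)\kappa$,
$$
   \P(L+K=\R^n)\le e^{-n^4}.
$$
\end{lemma}

\pr
Since $K\subset H$ and $H$ is not random, we may assume that $L+H=\R^n$. Let $S$
be the set of those $x\in H$ for which $(x+L)\cap H=\{x\}$. Every coset of $L$
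meets $H$, and the cosets that miss $S$ meet $H$ at least twice. Thus
$\vol(H)\ge2\det L-\vol(S)$, and so
$$
   \vol(S)\ge(2/n-e^{-n/200})\kappa .
$$
Removing from $S$ the sets $H\setminus V$ and $(1-\alpha)B$, whose volumes are
exponentially small compared with $\kappa$, we find a compact set
$S'\subset S$ of volume at least $\kappa/n$ on which
$1-\alpha<|x|\le1+\alpha$. The set of directions $U=\{x/|x| \mid x\in S'\}$
then satisfies $\sigma(U)\ge n^{-1}(1+\alpha)^{-n}$.

Suppose that $u_i=x/|x|$ for some $i\le m$ and $x\in S'$. Then $x\notin K$, and
no other point of $x+L$ lies in $H$. So $x\notin L+K$. Therefore
$$
   \P(L+K=\R^n)\le(1-\sigma(U))^m\le e^{-n^4},
$$
as claimed.
\qed

\medskip

\noindent
{\bf Proof of Theorem~\ref{covth}: \ }
Let $\NN\subset\FF_c$ be given by Lemma~\ref{net}. Since
$\tau^{-n}\ge1-3n^{-2}$, we have $\det(\tau^{-1}L_0)\ge(1/2+1/n)\kappa$ for
$L_0\in\NN$. By Lemma~\ref{singlecov}, (\ref{cap}) and the union bound, with
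probability at least
$$
   1-\exp(9n^3\ln n-n^4)-2mMe^{-n/128}>0
$$
the following two statements hold:
\begin{itemize}
\item[(a)] $\tau^{-1}L_0+K\ne\R^n$ for every $L_0\in\NN$;
\item[(b)] $|\la s,u_i\ra|\le1/4$ for all $s\in\Sigma$ and $i\le m$, and
consequently $\Sigma+\rho B\subset K$.
\end{itemize}
Fix such an outcome.

Let $L$ be a lattice with $L+K=\R^n$. By (a) and Lemma~\ref{net}(ii),
$L\notin\FF_c$. As $L+2B=\R^n$, this means that $\det L<(1/2+2/n)\kappa$. By
(\ref{volK}),
$$
   \theta_L(K)\ge\frac{1-e^{-n/200}}{1/2+2/n}\ge2-\frac9n .
$$

It remains to construct a thin covering by translates. Write $\Sigma=a+A$ with
$A\subset\Gamma$. We need a sparse set $Y\subset\Gamma$ with $A+Y=\Gamma$, and
we obtain it by the standard random choice of an additive complement
(cf.\ \cite{L}). Take an integer $\ell$ so large that the points of $A$ are
distinct in the finite group $\Gamma/\ell\Gamma$. Select each element of this
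group independently with probability $(\ln M)/M$. A given element is not the sum
of a selected element and an element of $A$ with probability at most $1/M$. For
each such uncovered element select one more element to cover it. For some
outcome this produces a union $Y$ of cosets of $\ell\Gamma$, of relative density
at most $(1+\ln M)/M$ in $\Gamma$, such that $A+Y=\Gamma$.

Consider the periodic set
$$
   P=\Gamma\cup\bigcup_{z\in Z}(Y+z-a).
$$
Since $\Gamma+V=\R^n$, by (\ref{holes}) every point outside $\Gamma+K$ belongs
to $\Gamma+z+\rho B$ for some $z\in Z$. On the other hand, by (b),
$$
   (Y+z-a)+K\supset Y+z+A+\rho B=\Gamma+z+\rho B .
$$
Thus $P+K=\R^n$, and by (\ref{volK})
$$
   \theta_T(K)\le(1+e^{-n/200})\Big(1+\frac{2m(1+\ln M)}{M}\Big).
$$
Finally, $m/M\le4n^5\big((1+\alpha)/(1+3\alpha)\big)^n$ and $\ln M\le n$. So the
right-hand side is at most $1+e^{-cn}$ for an absolute constant $c>0$ and all
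large $n$.
\qed

\end{document}
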